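\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,total={6in,9.1in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Determining a potential and a source from a single wave]
{Determining a potential and an unknown point source from a single wave in even dimensions}
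\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study inverse problems for the wave equation with a compactly supported potential when only one wave is observed. In every even space dimension we prove two global uniqueness theorems. First, one passive measurement of the wave emitted by an unknown point source determines the potential, the position of the source and its time profile. Second, one incident plane wave determines the potential. This settles uniqueness in the fixed angle inverse scattering problem in even dimensions, in particular in the plane. No smallness, symmetry or genericity is assumed. The key step uses the logarithmic branch point of the resolvent to show that the measured wave determines a second wave, supported on the other side of the same front.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sec 1}

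Most uniqueness theorems for the coefficients of a wave equation use \emph{active measurements}, in which infinitely many known inputs are applied. In a \emph{passive measurement} there is only one wave, and its source is unknown. Lin, Liu and Liu \cite{LLL} asked whether such a measurement identifies both the initial data and the function $f$ in $u_{tt}-\Delta u+f(x,t,u)=0$. Working in a bounded domain, they recovered the initial data when $f$ is known, and showed that uniqueness fails when $f$ may contain an arbitrary source term. For simultaneous recovery, even with $f=qu$, they used active measurements. The basic question that remains is whether one passive measurement can determine a source together with an \emph{arbitrary} time-independent medium.

This question has been studied intensively, largely because of photoacoustic tomography. In dimensions $n\geq2$, the available theorems restrict the medium. They assume harmonicity or a related structure \cite{LU,KM}, monotonicity \cite{KU}, piecewise constant coefficients \cite{KL}, a relation between the medium and the source \cite{Mo1}, or genericity \cite{FK}. We refer to \cite{Fe} for the one-dimensional problem and to \cite{Mo2} for the localization of sparse sources in an unknown medium. Other results use a large collection of point sources \cite{ISTU} or one specially designed source \cite{HLO}.

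The difficulty is already present when the source is known and as simple as possible. The \emph{fixed angle inverse scattering problem} asks whether a compactly supported potential $q$ is determined by the response to one incident plane wave. The \emph{point source problem} of geophysics asks the same for one impulsive point source. Both problems are formally determined. For the first one, uniqueness is known for small potentials \cite{BLM,BCL} and for generic potentials \cite{St}, and the leading singularities can be recovered \cite{Ru}. The closest results to ours are due to Rakesh and Salo \cite{RS1,RS2}, who proved that \emph{two} waves suffice: either two plane waves from opposite directions or, in three dimensions, a point source and an incoming spherical wave. They also obtained uniqueness from one plane wave for symmetric or horizontally controlled potentials. Related methods treat first order terms \cite{MPS} and, with a continuum of time delays, time-dependent coefficients \cite{ORS1,ORS2,FO}. To our knowledge, both single wave problems have remained open for general potentials in every dimension $n\geq2$.

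In this paper we prove uniqueness for both problems in all even dimensions, and we allow the point source to be unknown. Our results are the following.

\begin{itemize}
\item[(1)] One passive measurement determines an arbitrary smooth compactly supported potential, together with the position and the time profile of a point source. The source may lie inside the unknown medium. It is enough to observe the wave on a small exterior open set, from an arbitrarily late time onwards.

\item[(2)] The scattering amplitude for one incident direction determines an arbitrary smooth compactly supported potential. In the plane the potential only needs to be bounded.

\item[(3)] As consequences, a potential and initial data concentrated at a point are identified among all potentials and all compactly supported initial measures, and one incident direction determines an analytic nonlinearity $f(x,u)$, including its linear part.
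\end{itemize}

Let us explain the method. In even dimensions the outgoing Green function has the form $E(k)+J(k)\log k$, where $E$ and $J$ are entire in the frequency $k$. We replace $\log k$ by an independent variable $\ell$. By analytic continuation around $k=0$, the data are known at all the points $\ell=\log k+2\pi ip$, $p\in\Z$. Since $J$ is smoothing, the data at a fixed $k$ are a quotient of entire functions of $\ell$ of exponential type zero. They are therefore known for \emph{all} $\ell$, including the value that corresponds to the advanced Green function. In this way the measured wave, which lives behind its front, determines a wave that lives ahead of the same front. The two waves are then glued together and a Carleman estimate is applied.

The relation between the sheets of the even-dimensional resolvent is classical and is used in the theory of resonances; see \cite{CH}. The gluing argument is due to Rakesh and Salo \cite{RS1,RS2} and builds on the method of Bukhgeim and Klibanov \cite{BK}. We prove a version of it that allows rough potentials and a source inside the medium. The new step is Theorem \ref{thm:log}, which produces the second wave from the first. This step is not available in odd dimensions, and we do not settle that case.

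The paper is organized as follows. Section \ref{Sec 2} states the main results, and Section \ref{Sec 3} treats the forward problem. In Section \ref{Sec 4} we recover the advanced waves from the measured one. Section \ref{Sec 5} proves the uniqueness theorems. The Carleman estimate is proved in Appendix \ref{Sec A}.

\section{Statement of main results}\label{Sec 2}

Throughout, $n\geq2$ is even, and $\Omega\subseteq\{|x|<R_0\}$ is an open subset of $\R^n$ whose exterior $\Omega_e=\R^n\setminus\overline\Omega$ is connected. We fix an arbitrary nonempty open set $\cO\subseteq\Omega_e$ and an arbitrary time $T\geq0$. We write $\Box=\p_t^2-\Delta$. A solution is called \emph{retarded} if it vanishes for $t\ll0$. Potentials may be complex-valued.

Let $q\in C_c^\infty(\Omega)$ and $y\in\Omega$, and let $\lambda\in\mathcal E'(\R)$ be a compactly supported distribution. Let $u$ be the retarded solution of
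\begin{equation}\label{eq:point}
u_{tt}-\Delta u+q(x)u=\lambda(t)\delta_y(x)\quad\text{in }\R^n\times\R,
\end{equation}
and define the passive measurement $\Lambda_{q,y,\lambda}=u|_{\cO\times(T,\infty)}$.

\begin{itemize}
\item \textbf{Inverse problem 1.} Does $\Lambda_{q,y,\lambda}$ determine $q$, $y$ and $\lambda$?
\end{itemize}

\begin{thm}[Simultaneous recovery by one passive measurement]\label{thm:passive}
Let $q_j\in C_c^\infty(\Omega)$, $y_j\in\Omega$ and $\lambda_j\in\mathcal E'(\R)$ for $j=1,2$, with $\lambda_1\neq0$. If $\Lambda_{q_1,y_1,\lambda_1}=\Lambda_{q_2,y_2,\lambda_2}$, then
\[
q_1=q_2,\qquad y_1=y_2,\qquad \lambda_1=\lambda_2.
\]
\end{thm}

When the source is a pair of initial data, as in \cite{LLL}, one need not know in advance that it is a point source.

\begin{cor}\label{cor:initial}
For $j=1,2$, let $q_j\in C_c^\infty(\Omega)$, let $\varphi_j,\psi_j$ be finite measures with compact support in $\Omega$, and let $u_j$ solve
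\[
(\Box+q_j)u_j=0\ \text{ in }\R^n\times\R,\qquad u_j(\cdot,0)=\varphi_j,\quad \p_tu_j(\cdot,0)=\psi_j .
\]
Assume that $\varphi_1$ and $\psi_1$ are multiples of $\delta_y$ for some $y$, not both zero. If $u_1=u_2$ in $\cO\times(T,\infty)$, then $(\varphi_1,\psi_1,q_1)=(\varphi_2,\psi_2,q_2)$.
\end{cor}

\begin{rmk}
Some restriction on the source in \eqref{eq:point} is necessary. Indeed, adding $(\Box+q)w$ to it, with $w\in C_c^\infty(\Omega\times\R)$, does not change the data; compare \cite[Section 4]{LLL}. The freedom to discard the times $t\leq T$ is special to even dimensions. For $n=3$, $q=0$ and bounded $\cO$, the data vanish for large $T$ by Huygens' principle.
\end{rmk}

Next we consider plane waves.

\begin{defi}[Admissible potentials]
A potential $q$ is \emph{admissible} if $q\in C_c^\infty(\Omega)$, or if $n=2$ and $q\in L^\infty(\R^2)$ has compact support in $\Omega$.
\end{defi}

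Fix $\omega\in\Sp$. For $k>0$, let $P$ solve $(-\Delta+q-k^2)P=0$, with $P-e^{ikx\cdot\omega}$ satisfying the outgoing radiation condition. This problem is uniquely solvable outside a discrete subset of $(0,\infty)$, which is empty if $q$ is real. Up to a known factor, the scattering amplitude is
\[
\mathcal A_q(k,\theta,\omega)=\int_{\Omega} e^{-ikx\cdot\theta}q(x)P(x)\,dx,\qquad\theta\in\Sp .
\]

\begin{itemize}
\item \textbf{Inverse problem 2.} Does $\mathcal A_q(\cdot,\cdot,\omega)$, for one fixed $\omega$, determine $q$?
\end{itemize}

\begin{thm}[Fixed angle inverse scattering]\label{thm:angle}
Let $q_1,q_2$ be admissible and let $\omega\in\Sp$. Each of the following conditions implies $q_1=q_2$.
\begin{itemize}
\item[(a)] $\mathcal A_{q_1}(k,\theta,\omega)=\mathcal A_{q_2}(k,\theta,\omega)$ for all $(k,\theta)$ in a nonempty open subset of $(0,\infty)\times\Sp$.
\item[(b)] For one nonzero $h\in\mathcal E'(\R)$, the solutions of $(\Box+q_j)u_j=0$ with $u_j=h(t-x\cdot\omega)$ for $t\ll0$ agree in $\cO\times(T,\infty)$.
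\end{itemize}
\end{thm}

We end this section with a consequence for semilinear equations. Let $f\in C^\infty(\R^n\times\R;\R)$ vanish for $x$ outside a compact subset of $\Omega$, and let $f(x,0)=0$. For real $h\in C_c^\infty(\R)$, $T'\in\R$ and small $|\epsilon|$, the problem
\begin{equation}\label{eq:semi}
\Box u+f(x,u)=0\ \text{ for }t<T',\qquad u=\epsilon h(t-x\cdot\omega)\ \text{ for }t\ll0
\end{equation}
has a unique smooth solution, which depends smoothly on $\epsilon$. This is the standard consequence of the implicit function theorem in energy spaces; see for instance \cite[Section 3]{LLL}.

\begin{cor}[Recovery of a nonlinearity from one direction]\label{cor:semi}
Fix $\omega\in\Sp$ and let $f_1,f_2$ be as above. Suppose that for every $h$ and $T'$ the corresponding solutions of \eqref{eq:semi} agree in $\cO\times(-\infty,T')$ for all small $|\epsilon|$. Then $\p_u^pf_1(\cdot,0)=\p_u^pf_2(\cdot,0)$ for all $p\geq1$. In particular, $f_1=f_2$ if both are real-analytic in $u$.
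\end{cor}

\section{The forward problem}\label{Sec 3}

We use the Fourier--Laplace transform $\wh u(x;k)=\int e^{ikt}u(x,t)\,dt$. The constant $C$ may change from line to line.

\subsection{Well-posedness for a two-parameter family of Green functions}

Let $\nu=n/2-1$, which is an integer. For $\im k>0$, the decaying fundamental solution of $-\Delta-k^2$ is
\begin{equation}\label{eq:G}
\frac i4\Big(\frac{k}{2\pi|x|}\Big)^{\nu}H^{(1)}_\nu(k|x|)=E(x;k)+J(x;k)\log k,\qquad 0<\arg k<\pi,
\end{equation}
where
\begin{equation}\label{eq:J}
J(x;k)=-(2\pi)^{-n}k^{n-2}\int_{\Sp}e^{ikx\cdot\theta}\,d\theta .
\end{equation}
Here $E$ is entire and even in $k$, with values in $L^p_{\rm loc}(\R^n)$ for some $p>1$. This follows from $H^{(1)}_\nu=J_\nu+iY_\nu$ and the fact that $z^\nu\big(Y_\nu(z)-\frac2\pi J_\nu(z)\log z\big)$ is entire and even \cite[Section 10.8]{DLMF}. Set
\[
G_{k,\ell}=E(\cdot;k)+\ell J(\cdot;k),\qquad (k,\ell)\in\C^2 .
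\]
We have $(-\Delta-k^2)J=0$ and, by analytic continuation, $(-\Delta-k^2)E=\delta$. Thus every $G_{k,\ell}$ is a fundamental solution. It is even in $x$ and in $k$.

For $k\notin\R$, let $\ell_k$ be the logarithm, with imaginary part in $(0,\pi)$, of whichever of $\pm k$ lies in the upper half-plane. Then $G_{k,\ell_k}$ is the kernel of $(-\Delta-k^2)^{-1}$ on $L^2(\R^n)$. For $k>0$ and real $\ell=\log k$, $G_{k,\ell}$ is the outgoing fundamental solution.

For a bounded potential $q$ supported in $\Omega$, consider the Lippmann--Schwinger equation
\begin{equation}\label{eq:LS}
U+G_{k,\ell}*(qU)=v\quad\text{in }\R^n .
\end{equation}
Let $A_q(k,\ell)$ be the operator on $L^1(\Omega)$ defined by its left-hand side. We call $(k,\ell)$ \emph{regular} if $A_q(k,\ell)$ is invertible. In that case \eqref{eq:LS} has a unique solution $U\in L^1_{\rm loc}(\R^n)$ for every $v\in L^1_{\rm loc}(\R^n)$.

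\begin{lem}\label{lem:regular}
The regular pairs form an open set, on which $A_q^{-1}$ is holomorphic. The pair $(k,\ell_k)$ is regular if $|\im k|^2>\|q\|_\infty$. The pair $(e^\ell,\ell)$ is regular for all $\ell$ outside a closed discrete subset of $\C$.
\end{lem}

\begin{proof}
The family $A_q-I$ is entire. It is compact on $L^1(\Omega)$, because $G_{k,\ell}$ can be approximated in $L^1_{\rm loc}$ by smooth functions. Suppose that $A_q(k,\ell_k)U=0$. Repeated use of Young's inequality gives $U\in L^2(\Omega)$. Since $\big||\xi|^2-k^2\big|\geq|\im k|^2$ for $\xi\in\R^n$, we get
\[
\|U\|_{L^2(\Omega)}\leq|\im k|^{-2}\|q\|_\infty\|U\|_{L^2(\Omega)} .
\]
The Fredholm alternative now gives the second assertion. The third follows from the analytic Fredholm theorem, and the first is immediate.
\end{proof}

For $|\im k|$ large and $\ell=\ell_k$, we denote by $P(x;k,\theta)$ the solution of \eqref{eq:LS} with $v=e^{ikx\cdot\theta}$, and by $\cG(x;k)$ the solution with $v=G_{k,\ell_k}(x-y)$. Then
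\begin{equation}\label{eq:parity}
P(x;-k,-\theta)=P(x;k,\theta),\qquad \cG(x;-k)=\cG(x;k).
\end{equation}
Retarded solutions with compactly supported sources grow at most exponentially in time, by the energy estimates. Taking the transform of Duhamel's formula, we see that for $\im k$ large the solution of \eqref{eq:point} has transform $\wh\lambda\,\cG$. Likewise, the solution in Theorem \ref{thm:angle}(b) has transform $\wh h\,P(\cdot;k,\omega)$.

\subsection{One-sided waves}

\begin{defi}\label{def:wave}
Let $X\subseteq\R^n$ be open and let $\tau,a\in C^\infty(X)$, with $\tau$ real. A family $V(\cdot;k)\in L^\infty_{\rm loc}(X)$, defined for $\pm\im k$ large, is a \emph{$(\pm)$-wave with front $(\tau,a)$} if the following holds on every compact $K\subseteq X$. For $\pm\im k$ large,
\[
V(x;k)=e^{ik\tau(x)}\int e^{ik\sigma}B(x,\sigma)\,d\sigma,
\]
where $B=\p_\sigma^NB_0$ for some $N$ and some measurable $B_0$ that vanishes for $\pm\sigma<0$ and is $O(e^{C|\sigma|})$. Moreover, for some $\eps>0$ and some bounded function $b$,
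\[
B(x,\sigma)=a(x)\delta(\sigma)+b(x,\sigma)\quad\text{for }|\sigma|<\eps .
\]
\end{defi}

Thus $V$ is the transform of $B(x,t-\tau(x))$, which lives on one side of the surface $t=\tau(x)$. We shall use the following sufficient condition. Suppose that for $x\in K$ and $\pm\im k\geq\gamma>0$,
\begin{equation}\label{eq:criterion}
\begin{gathered}
e^{-ik\tau(x)}V(x;k)=a(x)+k^{-1}a'(x)+R_1(x;k)+R_2(x;k),\\
|a'|\leq C,\qquad |R_1|\leq C|k|^{-2},\qquad |R_2|\leq C|k|^Ne^{-\eps|\im k|},
\end{gathered}
\end{equation}
where $R_1,R_2$ are holomorphic in $k$ and $N$ is a nonnegative integer. Then $V$ has the required form on $K$. Indeed, $k^{-1}$ is the transform of $\mp iH(\pm\sigma)$, where $H$ is the Heaviside function. By inverting the transform and shifting the contour, $R_1$ and $k^{-N-2}R_2$ are transforms of functions of size $O(e^{\gamma|\sigma|})$, supported in $\pm\sigma\geq0$ and in $\pm\sigma\geq\eps$ respectively.

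The next two lemmas rest on the classical progressing wave and Hadamard expansions. In both, the remainder is estimated as follows. Let $q\in C_c^\infty(\Omega)$, let $\tau$ be Lipschitz with constant $1$, and fix $M$. Suppose that $F$ is supported in $\{t\geq\tau(x),\ |x|\leq t+C\}$ and has sufficiently many continuous, polynomially bounded derivatives. By finite speed of propagation, the retarded solution of $(\Box+q)r=F$ is supported in the same set. By the energy estimates and Sobolev embedding, $r\in C^M$, with derivatives of at most exponential growth in $t$. Integrating by parts in $t$, we get
\begin{equation}\label{eq:remainder}
|\wh r(x;k)|\leq C|k|^{-M}|e^{ik\tau(x)}|\quad\text{for $\im k$ large, locally uniformly in $x$.}
\end{equation}

\begin{lem}[Plane waves]\label{lem:plane}
Let $q$ be admissible. The solution of $(\Box+q)u=0$ that equals $\delta(t-x\cdot\theta)$ for $t\ll0$ has the form
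\begin{equation}\label{eq:planeform}
u=\delta(\sigma)+b(x,\sigma),\qquad\sigma=t-x\cdot\theta,
\end{equation}
where $b=0$ for $\sigma<0$ and $|b|\leq Ce^{C\sigma}$ locally uniformly in $x$. For $\pm\im k$ large, $P(\cdot;k,\theta)$ is a $(\pm)$-wave with front $(x\cdot\theta,1)$. If $q$ is smooth, then for every $M$ and for $\pm\im k$ large,
\begin{equation}\label{eq:Pexp}
e^{-ikx\cdot\theta}P(x;k,\theta)=1+k^{-1}\mu_\pm(x,\theta)+O(|k|^{-2})\quad\text{in }C^M(\Sp_\theta),
\end{equation}
locally uniformly in $x$, where $\mu_\pm$ are smooth.
\end{lem}

\begin{proof}
By \eqref{eq:parity} it suffices to treat the upper sign. First let $q$ be smooth. Define $a_p(x,\theta)$, vanishing for $x\cdot\theta\leq-R_0$, by
\[
2\theta\cdot\nabla a_0=-q,\qquad 2\theta\cdot\nabla a_{p+1}=(\Delta-q)a_p .
\]
These functions are smooth, have polynomially bounded derivatives, and are supported within distance $R_0$ of the line $\R\theta$. Then
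\[
u=\delta(\sigma)+\sum_{p=0}^Na_p\frac{\sigma_+^p}{p!}+r,\qquad
(\Box+q)r=\big((\Delta-q)a_N\big)\frac{\sigma_+^N}{N!},
\]
with $r$ retarded. This gives \eqref{eq:planeform}, and
\[
P=e^{ikx\cdot\theta}\Big(1+\sum_{p=0}^N(i/k)^{p+1}a_p\Big)+\wh r .
\]
For $N$ large, \eqref{eq:remainder} applies, with $M+2$ in place of $M$, to $r$ and to its $\theta$-derivatives of order at most $M$. This proves \eqref{eq:Pexp}.

Now let $n=2$ and let $q$ be bounded. The retarded fundamental solution $E_0$ of $\Box$ is nonnegative. The series $u-\delta(\sigma)=\sum_{p\geq1}u^{[p]}$, with $u^{[0]}=\delta(\sigma)$ and $u^{[p+1]}=-E_0*(qu^{[p]})$, has terms supported in $\{\sigma\geq0,\ t\geq-R_0\}$. Majorize $|q|$ by $\|q\|_\infty$ times the indicator function of $\{|x\cdot\theta|\leq R_0\}$. Then d'Alembert's formula gives $|u^{[1]}|\leq R_0\|q\|_\infty$. For $p\geq1$ we have
\[
\|u^{[p+1]}(\cdot,t)\|_\infty\leq\|q\|_\infty\int_{-R_0}^t(t-t')\|u^{[p]}(\cdot,t')\|_\infty\,dt' .
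\]
Hence the series converges and is bounded by $R_0\|q\|_\infty\cosh\big(\|q\|_\infty^{1/2}(t+R_0)\big)$. This proves \eqref{eq:planeform}. In both cases, \eqref{eq:planeform} shows that $P=\wh u$ is a $(+)$-wave.
\end{proof}

For a point source at $y$, we also need the following solution of $(-\Delta+q-k^2)\Psi=0$:
\begin{equation}\label{eq:Psi}
\Psi(x;k)=\int_{\Sp}P(x;k,\theta)P(y;k,-\theta)\,d\theta .
\end{equation}

\begin{lem}[Spherical waves]\label{lem:sphere}
Let $q\in C_c^\infty(\Omega)$, $X=\R^n\setminus\{y\}$, $\tau=|x-y|$ and $a=\tau^{(1-n)/2}$. There are nonvanishing holomorphic functions $c_\pm$ on $\{\pm\im k>0\}$, depending only on $n$, such that on compact subsets of $X$:
\begin{itemize}
\item[(1)] $c_+\cG$ satisfies \eqref{eq:criterion} with the upper sign and with $R_2=0$;
\item[(2)] $c_-\Psi$ satisfies \eqref{eq:criterion} with the lower sign.
\end{itemize}
\end{lem}

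\begin{proof}
We translate $y$ to the origin.

(1) We use Hadamard's construction \cite[Section 17.4]{Ho}. Let $E_p$ be $p!$ times the retarded fundamental solution of $\Box^{p+1}$. For $p\geq1$ one has $\Box E_p=pE_{p-1}$ and $-2\nabla_xE_p=xE_{p-1}$. For large $p$, $E_p$ is a constant multiple of $H(t)(t^2-|x|^2)_+^{p+(1-n)/2}$. Set
\[
\alpha_0=1,\qquad\alpha_p(x)=\int_0^1s^{p-1}\big((\Delta-q)\alpha_{p-1}\big)(sx)\,ds,
\]
so that $p\alpha_p+x\cdot\nabla\alpha_p=(\Delta-q)\alpha_{p-1}$. The retarded fundamental solution of $\Box+q$ is then
\[
\sum_{p=0}^N\alpha_pE_p+r,\qquad (\Box+q)r=\big((\Delta-q)\alpha_N\big)E_N .
\]
Take $N$ so large that \eqref{eq:remainder} holds with $M=3$.

The transform of $E_p$ is the $p$th derivative of \eqref{eq:G} with respect to $k^2$. It is a nonzero constant times $(k/\tau)^{\nu-p}H^{(1)}_{\nu-p}(k\tau)$. By Hankel's expansion \cite[Section 10.17]{DLMF}, which is uniform for $0\leq\arg k\leq\pi$,
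\[
\wh E_p=e^{ik\tau}k^{\frac{n-3}2-p}\,\tau^{\frac{1-n}2+p}\Big(\kappa_p+\frac{\kappa_p'}{k\tau}+O(|k|^{-2})\Big),\qquad\kappa_p\neq0 .
\]
This proves (1) with $c_+=\kappa_0^{-1}k^{(3-n)/2}$.

(2) Write $x=\tau\theta_0$. By \eqref{eq:Pexp},
\[
e^{-ik\tau}\Psi=\int_{\Sp}e^{ik\tau(\theta\cdot\theta_0-1)}\big(1+k^{-1}\mu(x,\theta)+O(|k|^{-2})\big)\,d\theta,
\]
where $\mu$ is smooth and the error is bounded in $C^M(\Sp)$, with $M$ as large as we wish. Insert a smooth cutoff in $\theta\cdot\theta_0$ that equals $1$ for $\theta\cdot\theta_0\geq1/2$ and $0$ for $\theta\cdot\theta_0\leq0$. Since $\im k<0$, the complementary part of the integral is $O(e^{-\tau|\im k|/2})$, and it contributes to $R_2$.

In the remaining part, the phase $(k/|k|)\tau(\theta\cdot\theta_0-1)$ has nonnegative imaginary part. Its only critical point is $\theta_0$, where it vanishes and is nondegenerate. The stationary phase theorem \cite[Theorem 7.7.5]{Ho} applies uniformly in $k/|k|$ and $x$. It shows that this part equals
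\[
\Big(\frac{2\pi}{ik\tau}\Big)^{\frac{n-1}2}\big(1+k^{-1}\mu'(x)+O(|k|^{-2})\big)
\]
with $\mu'$ bounded. This proves (2) with $c_-=(ik/2\pi)^{(n-1)/2}$.
\end{proof}

\section{Unique determination of the advanced waves}\label{Sec 4}

This section contains the main new step. Let $q_1,q_2$ be bounded and compactly supported in $\Omega$. Let $\cR\subseteq\C^2$ be the set of pairs that are regular for both potentials, and let
\[
Z=\{\ell\in\C:\ (e^\ell,\ell)\notin\cR\}.
\]
By Lemma \ref{lem:regular}, $Z$ is closed and discrete.

Let $h_0$ be an entire function. Let $F_1,F_2$ be entire functions with values in the finite measures on a compact subset of $\Omega$. For $(k,\ell)\in\cR$, let $U_j(k,\ell)$ solve
\begin{equation}\label{eq:Uj}
U_j+G_{k,\ell}*(q_jU_j)=h_0(k)e^{ikx\cdot\omega}+G_{k,\ell}*F_j(k).
\end{equation}
The difference $D=U_1-U_2$ is holomorphic on $\cR$ with values in $L^1_{\rm loc}(\R^n)$, and
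\begin{equation}\label{eq:D}
D(k,\ell)=G_{k,\ell}*f_{k,\ell},\qquad f_{k,\ell}=F_1-F_2-q_1U_1+q_2U_2 .
\end{equation}
In particular, $D(k,\ell)$ solves the Helmholtz equation in $\Omega_e$ and is real-analytic there.

\begin{thm}\label{thm:log}
Suppose that for every $\zeta\in C_c^\infty(\cO)$ there is an entire function $e_\zeta$ such that
\begin{equation}\label{eq:hyp}
\langle D(e^\ell,\ell),\zeta\rangle=e_\zeta(e^\ell)
\end{equation}
for all $\ell$ in a subset of $\C\setminus Z$ that has an accumulation point in $\C\setminus Z$. Then
\[
D(k,\ell)=0\ \text{ in }\Omega_e\quad\text{for every }(k,\ell)\in\cR .
\]
\end{thm}

We need a standard fact on Fredholm determinants \cite[Chapter IV and Theorem V.5.1]{GK}. Let $K$ be a trace class operator on a Hilbert space, with singular values $s_p$. Then $d(z)=\det(I+zK)$ is entire, and it vanishes exactly where $I+zK$ is not invertible. The function $d(z)(I+zK)^{-1}$ is entire too, and
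\begin{equation}\label{eq:det}
\max\big\{|d(z)|,\ \|d(z)(I+zK)^{-1}\|\big\}\leq\prod_p(1+|z|s_p)\leq C_\eps e^{\eps|z|}\quad\text{for every }\eps>0 .
\end{equation}

\begin{proof}[Proof of Theorem $\ref{thm:log}$]
The proof has three steps.

\medskip
{\it Step 1. Continuation to all sheets}
\medskip

\noindent Since $\C\setminus Z$ is connected, \eqref{eq:hyp} holds on all of it. Fix $k\neq0$ outside the countable set $\exp(Z)$, and let $\ell_0$ be a logarithm of $k$. For every $p\in\Z$ we have $(k,\ell_0+2\pi ip)\in\cR$ and
\begin{equation}\label{eq:sheets}
\langle D(k,\ell_0+2\pi ip),\zeta\rangle=e_\zeta(k).
\end{equation}

\medskip
{\it Step 2. Interpolation between the sheets}
\medskip

\noindent Define $\mathcal H:L^2(\Sp)\to L^1(\Omega)$ and $Q_j:L^1(\Omega)\to L^2(\Sp)$ by
\[
\mathcal Hg(x)=\int_{\Sp}e^{ikx\cdot\theta}g(\theta)\,d\theta,\qquad
Q_jU(\theta)=-\frac{k^{n-2}}{(2\pi)^n}\int_\Omega e^{-ikx\cdot\theta}q_jU\,dx .
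\]
Put $A_j=A_{q_j}(k,\ell_0)$. By \eqref{eq:J}, we have $A_{q_j}(k,\ell_0+z)=A_j+z\mathcal HQ_j$.

The operator $K_j=Q_jA_j^{-1}\mathcal H$ maps $L^2(\Sp)$ continuously into $C^\infty(\Sp)$, so it is of trace class. Let $d_j(z)=\det(I+zK_j)$. Then $A_j+z\mathcal HQ_j$ is invertible if and only if $d_j(z)\neq0$, and in that case
\[
(A_j+z\mathcal HQ_j)^{-1}=A_j^{-1}-zA_j^{-1}\mathcal H(I+zK_j)^{-1}Q_jA_j^{-1}.
\]
Both $G_{k,\ell_0+z}$ and the right-hand side of \eqref{eq:Uj} are affine in $z$. It follows from \eqref{eq:D} and \eqref{eq:det} that
\[
\Theta(z)=d_1(z)d_2(z)\big(\langle D(k,\ell_0+z),\zeta\rangle-e_\zeta(k)\big)
\]
extends to an entire function that is $O(e^{\eps|z|})$ for every $\eps>0$.

If $\Theta$ were not identically zero, Jensen's formula would show that it has $o(r)$ zeros in $|z|\leq r$. But $\Theta$ vanishes on $2\pi i\Z$ by \eqref{eq:sheets}. Hence $\Theta\equiv0$. The permitted values of $k$ are dense and $\cR$ is open, so by continuity
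\begin{equation}\label{eq:allell}
\langle D(k,\ell),\zeta\rangle=e_\zeta(k)\quad\text{for all }(k,\ell)\in\cR,\ \zeta\in C_c^\infty(\cO).
\end{equation}

\medskip
{\it Step 3. Vanishing of the entire part}
\medskip

\noindent Take a real $\ell\notin Z$ and put $k=e^\ell$. Choose $\ell'\neq\ell$ with $(k,\ell')\in\cR$, and write $f=f_{k,\ell}$ and $f'=f_{k,\ell'}$. By \eqref{eq:allell}, the function
\[
W=G_{k,\ell'}*f'-G_{k,\ell}*f
\]
vanishes in $\cO$, and hence in $\Omega_e$ by analyticity. Thus $W$ has compact support and $(-\Delta-k^2)W=f'-f$. Convolving with the fundamental solution $G_{k,\ell'}$ gives $W=G_{k,\ell'}*(f'-f)$. Comparing the two expressions for $W$, we obtain $(\ell'-\ell)J*f=0$.

By \eqref{eq:J} and the injectivity of the Fourier transform of measures on the sphere,
\[
\int e^{-ikx\cdot\theta}\,df(x)=0\quad\text{for all }\theta\in\Sp .
\]
So the outgoing solution $D(k,\ell)=G_{k,\ell}*f$ has zero far field pattern. By Rellich's lemma it vanishes in $\Omega_e$. Therefore $e_\zeta(e^\ell)=0$ for all real $\ell\notin Z$, which gives $e_\zeta\equiv0$. Now \eqref{eq:allell} shows that $D(k,\ell)=0$ in $\cO$, and hence in $\Omega_e$, for all $(k,\ell)\in\cR$.
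\end{proof}

\begin{rmk}\label{rmk:late}
Suppose that, for $\im k$ large, $D(k,\ell_k)$ is the transform of a retarded wave $u_1-u_2$ that vanishes in $\cO\times(T,\infty)$. Then $\langle u_1-u_2,\zeta\rangle$ has compact support in $t$, so its transform is entire. Hence \eqref{eq:hyp} holds on an open set of $\ell$.
\end{rmk}

\section{Simultaneous recovery of the source and the potential}\label{Sec 5}

We first show that two waves on opposite sides of a common front determine the potential. The argument follows the idea of \cite{RS1,RS2}, and it does not use the parity of $n$.

\begin{thm}\label{thm:two}
Let $q_1,q_2\in L^\infty(\R^n)$ have compact support in $\Omega$, and let $X=\R^n\setminus\{y\}$ for some point $y$. Let $\tau,a\in C^\infty(X)$, where $\tau$ is real, $|\nabla\tau|=1$ and $a$ has no zeros. For $j=1,2$ and for both signs, let $V_j^\pm$ be $(\pm)$-waves with front $(\tau,a)$ such that
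\[
(-\Delta+q_j-k^2)V_j^\pm=0\ \text{ in }X,\qquad V_1^\pm=V_2^\pm\ \text{ in }X\cap\Omega_e .
\]
Then $q_1=q_2$.
\end{thm}

\begin{proof}
Translate $y$ to the origin. Suppose that $m=q_1-q_2$ is not zero, and let
\[
R=\max\{|x|:\ x\in\supp m\}>0 .
\]

\medskip
{\it Step 1. Gluing the two waves}
\medskip

\noindent We have $(-\Delta+q_1-k^2)(V_1^\pm-V_2^\pm)=-mV_2^\pm$. By elliptic unique continuation, $V_1^\pm=V_2^\pm$ in the connected set $\{|x|>R\}$.

Apply Definition \ref{def:wave} on $K=\{R/4\leq|x|\leq2R\}$. This gives bounded functions $b_j^\pm$, vanishing for $\pm\sigma<0$, and a common $\eps>0$. Put $\sigma=t-\tau(x)$ and
\[
Q=\{(x,t):\ R/4<|x|<2R,\ |\sigma|<\eps\}.
\]
Regard $w^\pm=b_1^\pm-b_2^\pm$ as functions of $(x,t)\in Q$. By the injectivity of the Fourier--Laplace transform, they vanish for $|x|>R$ and satisfy
\begin{equation}\label{eq:wpm}
(\Box+q_1)w^\pm=-ma\,\delta(\sigma)-mb_2^\pm\quad\text{in }Q .
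\end{equation}
The singular terms cancel in the equation for $w=w^+-w^-$:
\begin{equation}\label{eq:w}
(\Box+q_1)w=-mb\quad\text{in }Q,\qquad b=b_2^+-b_2^-\in L^\infty(Q).
\end{equation}
Note also that $w^+=H(\sigma)w$.

\medskip
{\it Step 2. Regularity and the relation on the front}
\medskip

\noindent Fix $0<d<R/2$ with $4\sqrt{2Rd}<\eps$, and let $Q'=Q\cap\{|x|>R-d,\ |\sigma|<\eps/2\}$. We claim that $w\in H^1_{\rm loc}(Q')$.

Since $\Box w\in L^2(Q)$, microlocal $H^1$ regularity holds off the characteristic set and propagates along null bicharacteristics \cite[Theorem 26.1.4]{Ho}. Let $(x,t)\in Q'$ with $|x|\leq R$, and let $\theta\in\Sp$. Follow the light ray $(x+p\theta,t+p)$ in the direction in which $p\,x\cdot\theta\geq0$. Then $|x+p\theta|^2\geq|x|^2+p^2$, so the ray lies in $\{|x|>R\}$ when $|p|=\sqrt{2Rd}$. On the way $\sigma$ changes by at most $2|p|<\eps/2$, so the ray stays in $Q$. Since $w=0$ for $|x|>R$, the claim follows.

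Write $w^\flat(x)=w(x,\tau(x))$ for the trace on the front, and let $L=2\nabla\tau\cdot\nabla_x+\Delta\tau$. In the variables $(x,\sigma)$ we have $\Box=L\p_\sigma-\Delta_x$. Therefore
\[
\Box\big(H(\sigma)w\big)=H(\sigma)\Box w+(Lw^\flat)\,\delta(\sigma)\quad\text{in }Q' .
\]
This is immediate for smooth $w$, and it extends to our $w$ by mollification in $(x,t)$. Comparing with \eqref{eq:wpm}, we see that $(Lw^\flat+ma)\delta(\sigma)$ is a bounded function. It must then vanish, that is,
\begin{equation}\label{eq:front}
Lw^\flat=-ma\quad\text{for }R-d<|x|<2R .
\end{equation}

\medskip
{\it Step 3. The Carleman estimate}
\medskip

\noindent Choose smooth cutoffs as follows. The function $\chi_1(x)$ equals $1$ for $|x|\geq R-d/2$ and $0$ for $|x|\leq R-3d/4$. The function $\chi_2\in C_c^\infty(-\eps/2,\eps/2)$ equals $1$ on $[-\eps/4,\eps/4]$. Set $\chi=\chi_1(x)\chi_2(\sigma)$ and $v=\chi w$. Then $v\in H^1(Q)$ has compact support, and by \eqref{eq:w} and \eqref{eq:front},
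\begin{equation}\label{eq:v}
\Box v=-q_1v-\chi mb+[\Box,\chi]w,\qquad
Lv^\flat=-\chi_1ma+2(\nabla\tau\cdot\nabla\chi_1)w^\flat .
\end{equation}
Let $\Phi=|x|^2-\beta\sigma^2$ be the weight from Lemma \ref{lem:carleman}. The last term in each identity of \eqref{eq:v} is square integrable, and it is supported where
\[
\Phi\leq\Phi_0:=\max\{(R-d/2)^2,\ R^2-\beta\eps^2/16\}<R^2 .
\]
Put $I(s)=\int e^{2s|x|^2}|\chi_1m|^2\,dx$, and note that $\int_\R e^{-2s\beta\sigma^2}d\sigma=Cs^{-1/2}$. Since $|a|$ is bounded below on $K$, Lemma \ref{lem:carleman} and \eqref{eq:v} give
\[
I(s)+s^3\|e^{s\Phi}v\|_{L^2(Q)}^2\leq C\|e^{s\Phi}v\|_{L^2(Q)}^2+Cs^{-1/2}I(s)+Ce^{2s\Phi_0},
\]
with $C$ independent of $s$. For large $s$ the first two terms on the right are absorbed, so $I(s)\leq Ce^{2s\Phi_0}$. Letting $s\to\infty$ shows that $m=0$ almost everywhere in $\{|x|^2>\Phi_0\}$. This contradicts the definition of $R$.
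\end{proof}

We can now prove the main results. An index $j$ on $P$, $\cG$ or $\Psi$ refers to the potential $q_j$ and the point $y_j$.

\begin{proof}[Proof of Theorem $\ref{thm:passive}$]
We divide the proof into three steps.

\medskip
{\it Step 1. Construction of the second wave}
\medskip

\noindent Take $h_0=0$ and $F_j(k)=\wh\lambda_j(k)\delta_{y_j}$ in \eqref{eq:Uj}. By Remark \ref{rmk:late} and Theorem \ref{thm:log}, $U_1(k,\ell)=U_2(k,\ell)$ in $\Omega_e$ for all $(k,\ell)$ in the open set $\cR$. Setting $\ell=\ell_k$ gives
\begin{equation}\label{eq:sameG}
\wh\lambda_1\cG_1=\wh\lambda_2\cG_2\quad\text{in }\Omega_e,\text{ for }|\im k|\text{ large}.
\end{equation}

We may also differentiate in $\ell$. From \eqref{eq:Uj},
\begin{equation}\label{eq:dell}
\p_\ell U_j+G_{k,\ell}*(q_j\p_\ell U_j)=J*(\wh\lambda_j\delta_{y_j}-q_jU_j).
\end{equation}
Set $\ell=\ell_k$, and abbreviate $G=G_{k,\ell_k}$ and $P=P_j(\cdot;k,-\theta)$. The function $P$ is continuous and $e^{-ikx\cdot\theta}=P+G*(q_jP)$. Since $G$ is even in $x$,
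\[
\int e^{-ikx\cdot\theta}q_jU_j\,dx=\int q_jP\,\big(U_j+G*(q_jU_j)\big)\,dx=\wh\lambda_j\,\big(G*(q_jP)\big)(y_j).
\]
Hence the integral of $e^{-ikx\cdot\theta}$ against $\wh\lambda_j\delta_{y_j}-q_jU_j$ equals $\wh\lambda_jP_j(y_j;k,-\theta)$. By \eqref{eq:J}, the right-hand side of \eqref{eq:dell} is therefore
\[
-(2\pi)^{-n}k^{n-2}\,\wh\lambda_j\int_{\Sp}e^{ikx\cdot\theta}P_j(y_j;k,-\theta)\,d\theta .
\]
Solving \eqref{eq:dell} and recalling \eqref{eq:Psi}, we find $\p_\ell U_j(k,\ell_k)=-(2\pi)^{-n}k^{n-2}\wh\lambda_j\Psi_j$. Thus
\begin{equation}\label{eq:samePsi}
\wh\lambda_1\Psi_1=\wh\lambda_2\Psi_2\quad\text{in }\Omega_e,\text{ for }|\im k|\text{ large}.
\end{equation}

\medskip
{\it Step 2. The determination of the position}
\medskip

\noindent The zeros of $\wh\lambda_1$ are isolated. Hence \eqref{eq:sameG} and Lemma \ref{lem:sphere}(1) show that $\lambda_2\neq0$, and that
\[
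\cG_1(x;k)\cG_2(x';k)=\cG_1(x';k)\cG_2(x;k)\quad\text{for }x,x'\in\Omega_e .
\]
Let $k\to i\infty$ and compare the exponential rates given by Lemma \ref{lem:sphere}(1). We obtain
\[
|x-y_1|-|x-y_2|=|x'-y_1|-|x'-y_2| .
\]
Choose $x$ and $x'$ far out in opposite directions on a line containing $y_1$ and $y_2$. The two sides are then $|y_1-y_2|$ and $-|y_1-y_2|$. Hence $y_1=y_2=:y$.

\medskip
{\it Step 3. The determination of the potential and the time profile}
\medskip

\noindent Fix $x_0\in\Omega_e$ and put $\rho(k)=\cG_2(x_0;k)/\cG_1(x_0;k)$. By Lemma \ref{lem:sphere}(1) and \eqref{eq:parity}, $\rho$ is holomorphic for $\pm\im k$ large, and there
\begin{equation}\label{eq:rho}
\rho(k)=1+\rho_\pm k^{-1}+O(|k|^{-2})
\end{equation}
with constants $\rho_\pm$. By \eqref{eq:sameG} we have $\wh\lambda_1=\rho\wh\lambda_2$ in both half-planes. Dividing \eqref{eq:sameG} and \eqref{eq:samePsi} by $\wh\lambda_2$, whose zeros are isolated, gives
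\[
\rho\,\cG_1=\cG_2\quad\text{and}\quad\rho\,\Psi_1=\Psi_2\quad\text{in }\Omega_e .
\]
Define
\[
V_1^+=\rho c_+\cG_1,\qquad V_2^+=c_+\cG_2,\qquad V_1^-=\rho c_-\Psi_1,\qquad V_2^-=c_-\Psi_2 .
\]
By \eqref{eq:rho}, multiplication by $\rho$ preserves the form \eqref{eq:criterion} and its leading coefficient $a$. So Lemma \ref{lem:sphere} shows that $V_j^\pm$ are $(\pm)$-waves with the common front $\big(|x-y|,|x-y|^{(1-n)/2}\big)$. They solve $(-\Delta+q_j-k^2)V_j^\pm=0$ away from $y$, and Theorem \ref{thm:two} gives $q_1=q_2$. It follows that $\cG_1=\cG_2$ and $\rho=1$, so $\lambda_1=\lambda_2$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:angle}$]
Take $F_1=F_2=0$ in \eqref{eq:Uj}. In case (a) take $h_0=1$. The amplitudes are real-analytic in $\theta$, so they agree on all of $\Sp$ for $k$ in an interval. By Rellich's lemma, \eqref{eq:hyp} holds with $e_\zeta=0$ for $\ell$ in a real interval. In case (b) take $h_0=\wh h$, and use Remark \ref{rmk:late}.

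In both cases the zeros of $h_0$ are isolated, and Theorem \ref{thm:log} with $\ell=\ell_k$ gives
\begin{equation}\label{eq:sameP}
P_1(\cdot;k,\omega)=P_2(\cdot;k,\omega)\quad\text{in }\Omega_e,\text{ for }|\im k|\text{ large}.
\end{equation}
By Lemma \ref{lem:plane}, Theorem \ref{thm:two} applies with $\tau=x\cdot\omega$, $a=1$ and $V_j^\pm=P_j(\cdot;k,\omega)$. Hence $q_1=q_2$.
\end{proof}

\begin{rmk}
By \eqref{eq:parity}, the identity \eqref{eq:sameP} in the lower half-plane says that the responses to the incident direction $-\omega$ agree. For smooth real potentials one could therefore finish the proof by citing the theorem on two opposite directions in \cite{RS1}.
\end{rmk}

For the corollaries we use the following form of Tataru's unique continuation theorem \cite{Ta}. Let $q=q(x)$ be smooth. If $(\Box+q)u=0$ for $|t-t_0|<r$, and $u$ vanishes near $\{x_0\}\times(t_0-r,t_0+r)$, then
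\begin{equation}\label{eq:tataru}
u=0\quad\text{for }|x-x_0|+|t-t_0|<r .
\end{equation}
Distributional solutions are covered by mollifying in $t$.

\begin{proof}[Proof of Corollary $\ref{cor:initial}$]
The wave $H(t)u_j$ is the retarded solution with source $\delta'(t)\varphi_j+\delta(t)\psi_j$. So Theorem \ref{thm:log} applies with $h_0=0$ and $F_j(k)=\psi_j-ik\varphi_j$. For $\im k$ large, $U_j(k,\ell_k)$ is the transform of $H(t)u_j(x,t)$, and $-U_j(-k,\ell_k)$ is the transform of $H(t)u_j(x,-t)$. Hence $u_1=u_2$ in $\Omega_e\times\R$.

By finite speed of propagation for $u_1$, it follows that $u_2(x,t)=0$ for $x\in\Omega_e$ and $|t|<|x-y|$. By \eqref{eq:tataru}, $\varphi_2$ and $\psi_2$ vanish in the open ball with center $x_0$ and radius $|x_0-y|$, for every $x_0\in\Omega_e$. These balls cover $\R^n\setminus\{y\}$, so $\varphi_2$ and $\psi_2$ are multiples of $\delta_y$. Now Theorem \ref{thm:passive} applies, with each $\lambda_j$ a linear combination of $\delta$ and $\delta'$.
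\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:semi}$]
We use higher order linearization, as in \cite{KLU,LLL}. Differentiating \eqref{eq:semi} once at $\epsilon=0$ and applying Theorem \ref{thm:angle}(b), we get $\p_uf_1(\cdot,0)=\p_uf_2(\cdot,0)=:q$. By \eqref{eq:planeform}, the common first derivative of the solutions is $v_h=h(\sigma)+h*_\sigma b$, where $\sigma=t-x\cdot\omega$.

Let $p\geq2$, assume that the Taylor coefficients of order less than $p$ agree, and put $g=\p_u^p(f_1-f_2)(\cdot,0)$. The $\epsilon$-derivatives of the two solutions of order less than $p$ then agree. The difference $w_h$ of their $p$th derivatives is the retarded solution of
\[
(\Box+q)w_h=-gv_h^p .
\]
It grows at most exponentially and vanishes in $\cO\times\R$. Its transform is real-analytic in $\Omega_e$, so $w_h=0$ in $\Omega_e\times\R$.

Take $h(\sigma)=\kappa^{1/p}h_1(\kappa\sigma)$, where $h_1\in C_c^\infty(\R)$ and $\int h_1^p=1$, and let $\kappa\to\infty$. Then $h$ is bounded in $L^p$, $h^p\to\delta$, and $h*_\sigma b\to0$ locally uniformly. Thus $v_h^p\to\delta(\sigma)$, and the retarded solution of $(\Box+q)w=-g\delta(\sigma)$ vanishes in $\Omega_e\times\R$.

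The construction in Lemma \ref{lem:plane}, with $2\omega\cdot\nabla a_0=-g$, shows that $w$ is locally bounded and vanishes for $\sigma<0$. For $t>R_0$ it solves the homogeneous equation, so it vanishes for large $t$ by \eqref{eq:tataru}. The set $\{\sigma>0\}$ contains the forward light cone of each of its points. Uniqueness for the backward Cauchy problem therefore gives $w=0$ there. Hence $w=0$ and $g=0$, which completes the induction.
\end{proof}

\noindent $\bullet$ \textbf{Conclusion.}
\begin{itemize}
\item[(1)] In even dimensions, one plane wave determines every admissible potential. One passive wave from a point source determines every smooth compactly supported potential, together with the source.
\item[(2)] The argument uses analytic continuation in the frequency. It needs compactly supported potentials and, in the time domain, an unbounded observation interval. It gives no stability estimate.
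\item[(3)] We have not settled the odd-dimensional problems, where the Green function has no logarithm. Nor have we treated variable sound speeds or general extended sources, for which the retarded and advanced waves need not share a front.
\end{itemize}

\appendix

\section{A Carleman estimate with a trace on the front}\label{Sec A}

The estimate below combines a classical Carleman estimate \cite[Chapter 28]{Ho} with the energy identity. We include the short proof.

\begin{lem}\label{lem:carleman}
Let $\tau$ be real and smooth on $\{R/4\leq|x|\leq2R\}$, with $|\nabla\tau|=1$. Let $\sigma=t-\tau(x)$ and $Q=\{R/4<|x|<2R,\ |\sigma|<\eps\}$. There are $\beta,s_0,C>0$ such that, with $\Phi=|x|^2-\beta\sigma^2$ and $v^\flat(x)=v(x,\tau(x))$,
\[
\int e^{2s|x|^2}\big(|\nabla v^\flat|^2+|v^\flat|^2\big)\,dx
+\int_Qe^{2s\Phi}\big(s|\nabla_{x,t}v|^2+s^3|v|^2\big)
\leq C\int_Qe^{2s\Phi}|\Box v|^2
\]
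for all $s\geq s_0$ and all compactly supported $v\in H^1(Q)$ with $\Box v\in L^2(Q)$.
\end{lem}

\begin{proof}
By mollification, and by taking real and imaginary parts, we may assume that $v\in C_c^\infty(Q)$ is real. Let $\eta=dx^2-dt^2$, and write $\nabla^\eta$ for the gradient with respect to $\eta$. Put $Y=\nabla^\eta\Phi$ and $p=\eta(Y,Y)$. For $\beta=0$ we have $\Phi''-\eta=dx^2+dt^2$ and $p=4|x|^2$. We may therefore fix $\beta>0$ so small that
\begin{equation}\label{eq:convex}
\Phi''-\eta\geq\tfrac12(dx^2+dt^2),\qquad p\geq c>0\quad\text{on }Q .
\end{equation}

Let $z=e^{s\Phi}v$ and $F=-e^{s\Phi}\Box v$. Then $F=Sz+Nz$, where
\[
S=-\Box+s^2p,\qquad N=-s(2Y-\Box\Phi)
\]
are symmetric and skew-symmetric, respectively. Integration by parts gives
\begin{gather*}
\|F\|^2\geq2\langle Sz,Nz\rangle=4s\int\Phi''(\nabla^\eta z,\nabla^\eta z)+4s^3\int\Phi''(Y,Y)z^2-s\int(\Box^2\Phi)z^2,\\
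\int\eta(\nabla^\eta z,\nabla^\eta z)=s^2\int pz^2-\langle F,z\rangle\geq-\|F\|\,\|z\| .
\end{gather*}
By \eqref{eq:convex} we have $\Phi''(Y,Y)\geq p\geq c$, and so
\[
2s\|\nabla_{x,t}z\|^2+4cs^3\|z\|^2\leq\|F\|^2+4s\|F\|\,\|z\|+Cs\|z\|^2\leq2\|F\|^2+Cs^2\|z\|^2 .
\]
For large $s$ this proves the required bound for the integral over $Q$.

For the trace, let $\mathsf e=\frac12(v_t^2+|\nabla_xv|^2)$, so that $\p_t\mathsf e-\operatorname{div}_x(v_t\nabla_xv)=v_t\Box v$. Multiply this identity by $e^{2s\Phi}$ and integrate over $\{\sigma>0\}$. The flux density through $\{\sigma=0\}$ is
\[
\mathsf e+v_t\nabla\tau\cdot\nabla_xv=\tfrac12|\nabla_xv+v_t\nabla\tau|^2=\tfrac12|\nabla v^\flat|^2 .
\]
Hence
\[
\int e^{2s|x|^2}|\nabla v^\flat|^2\,dx\leq C\int_Qe^{2s\Phi}\big(s|\nabla_{x,t}v|^2+|\Box v|^2\big).
\]
Similarly, integrating $\p_t(e^{2s\Phi}v^2)$ over $\{\sigma>0\}$ gives
\[
\int e^{2s|x|^2}|v^\flat|^2\,dx\leq C\int_Qe^{2s\Phi}(sv^2+v_t^2).
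\]
Both right-hand sides are controlled by the bound already proved.
\end{proof}

\end{document}
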